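\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Lat}{\mathcal L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bA}{\mathbf A}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bB}{\mathbf B}
\newcommand{\g}{\mathfrak g}
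\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Bf}{\mathsf B}
\newcommand{\word}{\mathsf w}
\newcommand{\St}{\mathrm{St}}
\newcommand{\dell}{\delta_{\mathrm{ell}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Discrete series for $p$-adic symmetric spaces]
{Discrete series and elliptic tori for symmetric spaces over $p$-adic fields}
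\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric space of a connected reductive group over a $p$-adic
field. We prove that $X$ has a discrete series modulo the center. In
contrast with the real case there is no rank condition, and $p$ is
arbitrary. If $X$ has no factor in two explicit families, which occur only
for odd $p$, then it has relatively cuspidal representations. For a
semisimple group, the cuspidal and discrete parts of the Plancherel mass of
a shrinking ball in $X$ converge to the probability that a random cotangent
vector is elliptic. This probability vanishes exactly in the presence of
such a factor, which answers a question of Matringe on elliptic tori. The
proof uses the congruence cells of Lapid and Shusterman, a descent on
restricted root systems, and shuffle products of apartments.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
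\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ and let $\theta$ be an involution of
a connected reductive $F$-group $\bG$. Fix an $F$-subgroup $\bH$ of finite
index in $\bG^\theta$. Write $G$ and $H$ for the groups of $F$-points and $Z$
for the center of $G$, and put
\[
X=ZH\backslash G.
\]
A \emph{discrete series} of $X$ is an irreducible subrepresentation of
$L^2(X)$. A \emph{relatively cuspidal representation} is an irreducible
subrepresentation of $C_c^\infty(X)$; its closure is a discrete series.
A real semisimple symmetric space has a discrete series exactly when it has
a compact Cartan subspace \cite{FJ80,OM84}. Over $F$, discrete series are
the building blocks of the Plancherel formula \cite{SV17,Del18}. Their
existence has been known only in special cases, or under a hypothesis on
tori whose range of validity was itself open \cite{Mat25}. We settle both
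existence questions.

\subsection{The main result}

The adjoint group of $\bG$ is a product $\prod_i\Res_{F_i/F}\bG_i$ on which
$\theta$ acts through involutions $\theta_i$ of the $\bG_i$, possibly trivial.
Here each $\bG_i$ is geometrically either simple or a product of two simple
groups exchanged by $\theta_i$. We call the pairs $(\bG_i,\theta_i)$ the
\emph{factors} of $X$. A factor is \emph{exceptional} if $p$ is odd,
$\bG_i=\PGL(V)$ and $\theta_i(g)=(g^*)^{-1}$, where $g^*$ is the adjoint of
$g$ and $V$ is one of the following spaces.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item A quadratic space over $F_i$ such that $4\nmid\dim V$ and $\SO(V)$ is
not quasi-split.
\item A skew-hermitian space of odd rank at least $3$ and trivial
discriminant over the quaternion division algebra over $F_i$.
\end{enumerate}
For odd $p$ we also call these spaces $V$ exceptional.

\begin{introtheorem}[Existence of discrete series]\label{thm:A}
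The space $X$ has a discrete series. If no factor of $X$ is exceptional, in
particular if $p=2$, then $X$ has a relatively cuspidal representation, and
it has infinitely many inequivalent ones unless $\theta$ is trivial on the
derived group of $\bG$.
\end{introtheorem}

For an exceptional factor, the discrete series that we find is a twist of
the Steinberg representation. In Example~\ref{ex:sl3} it is the only discrete
series, so the second assertion does not hold for all $X$. We do not decide
whether some other exceptional space has a relatively cuspidal
representation. By the next two theorems, the discrete spectrum of every
exceptional space has density zero.

\subsection{The elliptic density}

Suppose that $\bG$ is semisimple, and let $\g=\h\oplus\q$ be the decomposition
of its Lie algebra into the eigenspaces of $\theta$ for $1$ and $-1$. The
Killing form identifies $\q$ with the cotangent space of $X$ at the base
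point $x_0$. A torus is \emph{$\theta$-split} if $\theta$ inverts its
elements. A \emph{Cartan torus} is an $F$-torus which is maximal
$\theta$-split over $\bar F$. A regular element $\lambda\in\q$ is tangent to a
unique Cartan torus $\bA_\lambda$, and we call $\lambda$ \emph{elliptic} if
$\bA_\lambda$ is anisotropic.

Let $\Lat\subset\g$ be a lattice with dual lattice $\Lambda$, and put
$\Lambda_\q=\Lambda\cap\q$. Let $\dell$ be the measure of the elliptic set for
the probability Haar measure $\nu$ on $\Lambda_\q$. For large $n$ put
$K_n=\exp(\pp^n\Lat)$, where $\pp$ is the maximal ideal of the ring of
integers of $F$. Let $f_n\in L^2(X)$ be the characteristic function of
$x_0K_n$, divided by its norm. Write $\Pi_{\mathrm{cusp}}$ and
$\Pi_{\mathrm{disc}}$ for the orthogonal projections onto the closed spans of
the relatively cuspidal representations and of the discrete series.

\begin{introtheorem}[Plancherel mass]\label{thm:B}
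Both $\|\Pi_{\mathrm{cusp}}f_n\|^2$ and $\|\Pi_{\mathrm{disc}}f_n\|^2$ tend to
$\dell$ as $n\to\infty$.
\end{introtheorem}

\begin{introtheorem}[Anisotropic Cartan tori]\label{thm:C}
The following are equivalent: $\dell>0$; there is an anisotropic Cartan
torus; no factor of $X$ is exceptional.
\end{introtheorem}

\subsection{Idea of the proof}

Lapid and Shusterman \cite{LS26} split the Plancherel measure of a group
according to the characters of an abelian quotient $K_{n-r}/K_n$. These are
indexed by small cosets in the dual Lie algebra, called cells. They show that
a typical cell determines whether the representations containing its
character are square-integrable. We apply their decomposition to $f_n$. The
cells which occur are those meeting $\q$, and they occur with equal mass.

For a cell around a generic elliptic element, all the eigenfunctions on $X$
are supported in one compact set. They therefore generate relatively cuspidal
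representations (\S\ref{sec:elliptic}). Around a regular element which is not
elliptic, the averaging operator of \cite{LS26} is an isometry of the
eigenspace. We build it from a $\theta$-split cocharacter, so that its powers
move functions supported near $x_0$ off to infinity. Such functions have no
discrete component (\S\ref{sec:nonelliptic}).

It remains to see when there are elliptic elements. A descent to subsystems
reduces this to restricted root systems of type $\mathrm A$, where it is a
question about trace forms of field extensions (\S\ref{sec:density}). For an
exceptional factor we integrate invariant functions on the flag manifold
against the Steinberg representation. A computation in a shuffle algebra
shows that the result is nonzero (\S\ref{sec:steinberg}).

\subsection{Relation to earlier work}

Relatively cuspidal representations were introduced by Kato and Takano
\cite{KT08}. Murnaghan constructs them from a suitable tame elliptic torus,
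under tameness hypotheses \cite{Mur17}, and Smith constructs discrete series
for two quotients of $\GL_n$ \cite{Smi18}. The closest result is due to
Matringe \cite{Mat25}. Extending the method of Beuzart-Plessis \cite{BP16},
he proves for odd $p$ that relatively cuspidal representations exist if some
Cartan torus is anisotropic modulo the center, and he raises the question of
the existence of such tori. Proposition~\ref{prop:elliptic} is a form of his
implication for individual cells and all $p$. When $X$ is a group,
Theorem~\ref{thm:C} is Kneser's theorem \cite[Theorem~6.21]{PR94}, and
Theorem~\ref{thm:B} is proved in \cite{LS26} with an error term. For real
homogeneous spaces, open sets of elliptic covectors produce discrete series
by \cite{HW17} and \cite[\S12]{DKKS21}.

Lemmas~\ref{lem:extension} and~\ref{lem:isometry} adapt \cite[\S5]{LS26}. The
obstruction behind (E1) is visible in the work of Hakim and Lansky
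\cite{HL12}, Hakim \cite{Hak13} and Zou \cite{Zou20} on orthogonal periods of
supercuspidal representations of $\GL_n$. Wang and Zou determine the
$\SO(V)$-invariant forms on the Steinberg representation of $\GL_n(F)$ using
the affine building \cite{WZ24}. We need similitude groups and quaternionic
forms as well, and we work in the spherical building. The product of
apartment classes used there is the one studied in \cite{MNP20}.

\section{Preliminaries}

Except in \S\ref{sec:proofA}, the group $\bG$ is semisimple.

\subsection{Notation}

Let $\OO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. Let $\psi$
be a character of $F$ such that $\OO$ is the largest fractional ideal in its
kernel. Algebraic groups are written in boldface and their groups of
$F$-points in italics. The Killing form is $\langle\cdot,\cdot\rangle$. The group
$G$ acts on $L^2(X)$ by right translation $\rho$, and $(\cdot,\cdot)$ is the
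inner product. Constants $C$ are independent of the levels $n$ and $s$.

We define $\exp$ by the matrix series in a faithful representation of $\bG$.
For large $s$ the set $K_s=\exp(\pp^s\Lat)$ is a compact open subgroup, and for
$Y,Y'\in\pp^s\Lat$ the Campbell--Hausdorff formula gives
\begin{equation}\label{eq:bch}
\log(e^Ye^{Y'})\in Y+Y'+\pp^{2s-C}\Lat,\qquad
\log[e^Y,e^{Y'}]\in[Y,Y']+\pp^{3s-C}\Lat.
\end{equation}
The map $\exp$ commutes with conjugation. It sends $\pp^s\Lat\cap\Lie\bH'$ into
$H'$ for every algebraic $F$-subgroup $\bH'$.

\subsection{Cartan tori}\label{sec:cartan}

The following facts are standard \cite{KR71,Ric82,HW93}. Every $\theta$-split
$F$-torus lies in a Cartan torus. The Cartan tori are conjugate under
$\bH(\bar F)$, and they form finitely many classes under $H$. If $\bA$ is one of
them, with Lie algebra $\fa$ and centralizer $\bL$, then
$\bL=(\bL\cap\bH)\bA$. By the finiteness of Galois cohomology, $(L\cap H)A$ has
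finite index in $L$. The nonzero weights of $\bA_{\bar F}$ on $\g_{\bar F}$ form a
root system $\Sigma$, possibly not reduced, called the \emph{restricted root
system}. Its irreducible components are the restricted root systems of the
factors with $\theta_i\ne1$, each repeated $[F_i:F]$ times.

An element $\lambda\in\q$ is \emph{regular} if $0$ is a root of the
characteristic polynomial of $\ad\lambda$ with the least possible multiplicity,
namely $\dim\bL$. It is then semisimple and tangent to a unique Cartan torus
$\bA_\lambda$, and $\lambda$ and $\bA_\lambda$ have the same centralizer. The map
$H/(L\cap H)\times\fa\to\q$ is a local isomorphism at the regular points of
$\fa$. Hence the elliptic set is open. As it is stable under $F^\times$, we have
$\dell>0$ if and only if there is an anisotropic Cartan torus.

Call $\lambda$ \emph{generic} if it is regular and is not tangent to a proper
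$F$-subtorus of $\bA_\lambda$. A torus has only countably many subtori, so almost
every element of $\q$ is generic.

\subsection{Quadratic and skew-hermitian spaces}\label{sec:forms}

All forms are non-degenerate. The discriminant of a quadratic space of
dimension $2k$ is $(-1)^k\det$. That of a skew-hermitian space
$\langle u_1,\dots,u_k\rangle$ over a quaternion algebra is $\prod u_i^2$. Both lie
in $F^\times/F^{\times2}$. This group has order $4$ for odd $p$, and order
$2^{[F:\Q_2]+2}$ for $p=2$. We use the following facts; see
\cite[Chapters~6 and~10]{Sch85} for (F1) and (F3), and \cite[\S2]{Mil69} for (F2).
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item A quadratic space of dimension at least $2$ represents at least two
square classes. In odd dimension at least $3$ there are two similarity
classes, one of them split. In even dimension there are at most two isometry
classes with a given discriminant, and exactly two if the discriminant is
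nontrivial. The group $\SO(V)$ fails to be quasi-split exactly when the
anisotropic kernel of $V$ has dimension $3$ or $4$.
\item There is a unique anisotropic quadratic space of dimension $4$, and its
discriminant is trivial. For a finite extension $K/F$, the transfer under
$\Tr_{K/F}$ of this space over $K$ is not hyperbolic.
\item Skew-hermitian spaces over the quaternion division algebra are
classified by rank and discriminant. The discriminants in rank one are the
nontrivial classes. A space of odd rank and trivial discriminant has an
anisotropic kernel of rank $3$.
\end{enumerate}

\subsection{Cells}

For large $n$ put
\[
r=\lfloor2n/5\rfloor,\qquad b=n-r.
\]
The margins $b-r=2b-n$ and $2r-b=3r-n$ tend to infinity with $n$. By
\eqref{eq:bch}, for $\lambda\in\Lambda$ the formula
\[
\chi_{n,\lambda}(e^Y)=\psi(\varpi^{-n}\langle\lambda,Y\rangle),\qquad Y\in\pp^b\Lat,
\]
defines a character of $K_b/K_n$. This gives a bijection between the
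\emph{cells} $\lambda+\pp^r\Lambda$ and the characters of $K_b/K_n$. Those trivial
on $K_b\cap ZH=\exp(\pp^b\Lat\cap\h)$ correspond to
$\Lambda_\q/\pp^r\Lambda_\q$. For $\lambda\in\Lambda_\q$, let $f_{n,\lambda}$ be the
function supported on $x_0K_b$ with
\[
f_{n,\lambda}(x_0k)=\vol(x_0K_b)^{-1/2}\chi_{n,\lambda}(k),\qquad k\in K_b.
\]

\begin{lemma}[Decomposition into cells]\label{lem:fourier}
For every orthogonal projection $\Pi$ of $L^2(X)$ commuting with $G$,
\[
\|\Pi f_n\|^2=\int_{\Lambda_\q}\|\Pi f_{n,\lambda}\|^2\,d\nu(\lambda).
\]
\end{lemma}

\begin{proof}
Let $N=[\Lambda_\q:\pp^r\Lambda_\q]=\vol(x_0K_b)/\vol(x_0K_n)$. Summing the
characters of $K_b/(K_b\cap ZH)K_n$ gives $f_n=N^{-1/2}\sum f_{n,\lambda}$, where
$\lambda$ runs over $\Lambda_\q/\pp^r\Lambda_\q$. The vectors $\Pi f_{n,\lambda}$
transform under distinct characters of $K_b$, so they are orthogonal.
\end{proof}

\section{Elliptic cells and relatively cuspidal representations}\label{sec:elliptic}

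\begin{lemma}[Compactness]\label{lem:compact}
A generic elliptic element $\lambda\in\q$ has a neighborhood $\omega$ in $\g$ such
that
\[
X_\omega=\{x_0g:\Ad(g)\omega\cap\q\ne\emptyset\}
\]
is relatively compact in $X$.
\end{lemma}

\begin{proof}
Let $\lambda_k\to\lambda$ in $\g$ and let $g_k\in G$ satisfy
$\mu_k=\Ad(g_k)\lambda_k\in\q$. It suffices to show that $x_0g_k$ has a
convergent subsequence.

The characteristic polynomial of $\ad\mu_k$ tends to that of $\ad\lambda$, so
$\mu_k$ is regular for large $k$. After multiplying $g_k$ on the left by an
element of $H$ and passing to a subsequence, all the $\mu_k$ are tangent to one
Cartan torus $\bA'$. Let $\bL'$ be its centralizer, put $\fl'=\Lie\bL'$, and let
$\fl=\ker\ad\lambda$. The spaces $\ker\ad\lambda_k=\Ad(g_k)^{-1}\fl'$ have the same
dimension as $\fl$, so they converge to $\fl$ in the Grassmannian. They lie in
the geometric $\bG$-orbit of $\fl$. The orbit map is smooth, hence open on
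$F$-points, so $\ker\ad\lambda_k=\Ad(\gamma_k)\fl$ with $\gamma_k\to1$ in $G$.
Replacing $g_k$ by $g_k\gamma_k$ and $\lambda_k$ by $\Ad(\gamma_k)^{-1}\lambda_k$, we
may assume that $\Ad(g_k)\fl=\fl'$.

The group $L'$ has finite index in the normalizer of $\fl'$. Along a further
subsequence we therefore have $g_k\in L'g$ with $g$ fixed. Since $L'$ fixes
$\mu_k$, this gives $\Ad(g)\lambda_k=\mu_k$. In the limit, $\Ad(g)\lambda$ is tangent
to $\bA'$. As $\lambda$ is generic, $g\bA_\lambda g^{-1}\subset\bA'$, and equality
holds by dimension. Thus $A'$ is compact. Since $(L'\cap H)A'$ has finite index
in $L'$, the set $x_0L'g$ is compact, and it contains the points $x_0g_k$.
\end{proof}

\begin{proposition}[Elliptic cells]\label{prop:elliptic}
Let $\lambda\in\Lambda_\q$ be generic and elliptic. For all large $n$, the
function $f_{n,\lambda}$ lies in a finite sum of relatively cuspidal
representations containing $\chi_{n,\lambda}$. If $\q\ne0$, infinitely many
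inequivalent representations arise as $n$ varies.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the Hecke algebra of $G$ and let $e\in\mathcal H$ be the
idempotent which projects onto the $\chi_{n,\lambda}$-eigenspace of $K_b$. Put
$W=eC_c^\infty(X)$. If a function in $W$ is nonzero at $x_0g$, then
$\chi_{n,\lambda}$ is trivial on $K_b\cap g^{-1}Hg$. Hence $\varpi^{-n}\lambda$ pairs
integrally with $\pp^b\Lat\cap\Ad(g)^{-1}\h$. By duality,
\[
\lambda\in\pp^r\Lambda+\Ad(g)^{-1}\q.
\]
For large $n$ the cell $\lambda+\pp^r\Lambda$ is contained in the neighborhood
$\omega$ of Lemma~\ref{lem:compact}. Then all the functions in $W$ are supported
in $X_\omega$, and $W$ is finite-dimensional.

The algebra $e\mathcal He$ is closed under adjoints, so $W$ is a direct sum of
simple $e\mathcal He$-modules. Let $W_1$ be one of them and put
$\pi=\mathcal HW_1\subset C_c^\infty(X)$. Then $e\pi=W_1$. A proper
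subrepresentation $\pi'$ of $\pi$ does not contain $W_1$, so $e\pi'=0$. It is thus
orthogonal to $W_1$, hence to $\pi$, hence zero. So $\pi$ is irreducible. Since
$f_{n,\lambda}\in W$, the first assertion follows.

Suppose that one such $\pi$ contains $\chi_{n,\lambda}$ for infinitely many $n$,
and choose $s$ with $\pi^{K_s}\ne0$. The translates of $\pi^{K_s}$ span $\pi$, so a
nonzero $\chi_{n,\lambda}$-eigenvector pairs nontrivially with one of them. Thus
$\chi_{n,\lambda}$ is trivial on $K_b\cap gK_sg^{-1}$ for some $g$, and
$\lambda\in\pp^r\Lambda+\Ad(g)\pp^{n-s}\Lambda$. Taking characteristic polynomials and
letting $n\to\infty$, we see that $\ad\lambda$ is nilpotent. A regular $\lambda$ has
this property only if $\q=0$.
\end{proof}

\section{Non-elliptic cells and the Plancherel limit}\label{sec:nonelliptic}

\begin{proposition}[Non-elliptic cells]\label{prop:nonelliptic}
Let $\lambda\in\Lambda_\q$ be regular and not elliptic. For all large $n$, the
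function $f_{n,\lambda}$ is orthogonal to every discrete series of $X$.
\end{proposition}

Choose a nontrivial $F$-cocharacter $\eta$ of $\bA_\lambda$ and put
$t=\eta(\varpi)$. Write $\g=\uu\oplus\m\oplus\uu^-$ for the sums of the weight
spaces of $\eta$ with positive, zero and negative weights. Let $P^-$ be the
parabolic subgroup with Lie algebra $\m\oplus\uu^-$. Since $\theta$ inverts
$\eta$, it exchanges $\uu$ and $\uu^-$. The element $\lambda$ is fixed by $\eta$, and
$\ker\ad\lambda\subset\m$. Hence the form
\[
\Bf(Y,Y')=\langle\lambda,[Y,Y']\rangle
\]
pairs only opposite weight spaces, and it is a perfect pairing of $\uu$ with
$\uu^-$. In this section $\chi=\chi_{n,\lambda}$, constants may depend on $\lambda$,
and $n$ is large.

\subsection{Extending the character}

Fix a lattice $\Lat'=\Lat_+\oplus\Lat_0\oplus\Lat_-\subset\Lat$ which is the sum of
its intersections with the weight spaces, the three summands lying in $\uu$,
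$\m$ and $\uu^-$. Put
\begin{gather*}
\fs=\{Y\in\uu:\Bf(Y,\Lat_-)\subset\pp^r\},\qquad
\fs^-=\{Y'\in\uu^-:\Bf(\Lat_+,Y')\subset\pp^r\},\\
J_0=\exp(\pp^b\Lat'),\qquad J=\exp(\fs+\pp^b\Lat'),\qquad
S=\exp\fs,\qquad R=\exp(\pp^b\Lat_0\oplus\pp^b\Lat_-).
\end{gather*}
Fix $C$ such that $\fs$, $\fs^-$ and $\Ad(t)^{-1}\fs$ lie in $\pp^{r-C}\Lat$.
Because $3r-n\to\infty$, the estimates \eqref{eq:bch} show that $J_0$ is a normal
subgroup of $K_{r-C}$, that $\log$ identifies the quotient with the additive
group $\pp^{r-C}\Lat/\pp^b\Lat'$, and that
\begin{equation}\label{eq:commutator}
\chi([e^Y,e^{Y'}])=\psi(\varpi^{-n}\Bf(Y,Y')),\qquad Y,Y'\in\pp^{r-C}\Lat.
\end{equation}
Also $\pp^b\Lat_+\subset\fs$, because $b-r\to\infty$. It follows that $J$, $S$ and $R$
are groups and that $J=SJ_0$. The Iwahori factorization of $J_0$ gives $J=SR$.

\begin{lemma}[Extension and normalization]\label{lem:extension}
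There is a character $\tau$ of $J$ which is trivial on $S$ and equals $\chi$ on
$J_0$. The function $f_{n,\lambda}$ is a finite sum of translates of
$\tau$-eigenfunctions of $J$ supported in $x_0K_{r-C}$.
\end{lemma}

\begin{proof}
We have $\Bf(\fs,\pp^b\Lat')\subset\pp^n$, so conjugation by $S$ fixes
$\chi|_{J_0}$ by \eqref{eq:commutator}. Moreover $\chi$ is trivial on $S\cap J_0$,
since $\lambda$ is orthogonal to $\uu$. This gives $\tau$.

The function $f_{n,\lambda}$ is a $\chi$-eigenfunction of $J_0\subset K_b$. It is
therefore the sum of its projections to the eigenspaces of $J$ for the
characters $\tau\epsilon$, where $\epsilon$ runs over the characters of
$J/J_0\simeq\fs/\pp^b\Lat_+$. Each $\epsilon$ has the form
$Y\mapsto\psi(\varpi^{-n}\Bf(Y,Y'))$ with $Y'\in\fs^-$. By \eqref{eq:commutator},
$\tau\epsilon$ is conjugate to $\tau$ under an element of $\exp\fs^-\subset K_{r-C}$.
Translating each projection by such an element proves the second assertion.
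\end{proof}

\subsection{The averaging operator}

Let $\mathcal W\subset L^2(X)$ be the $\tau$-eigenspace of $J$. For a compact subgroup
$S_1$ let $e_{S_1}$ be the operator of averaging over $S_1$. All our lattices are
sums of their weight components, so $tSt^{-1}\subset S$ and $t^{-1}Rt\subset R$. Put
\[
S'=t^{-1}St,\qquad I=[S':S],\qquad T=I^{1/2}e_S\,\rho(t).
\]

\begin{lemma}[Isometry]\label{lem:isometry}
The operator $T$ maps $\mathcal W$ isometrically into itself, and
$(T^jv,v)=I^{j/2}(\rho(t^j)v,v)$ for $v\in\mathcal W$ and $j\ge0$.
\end{lemma}

\begin{proof}
Let $v\in\mathcal W$. Since $t$ fixes $\lambda$, we have $\tau(t^{-1}yt)=\tau(y)$ for
$y\in R$. Thus $\rho(t)v$ is a $\tau$-eigenvector of $R$. As $J=SR$, its projection
to $\mathcal W$ is $e_S\rho(t)v$. So $T$ preserves $\mathcal W$. The relation
$e_S\rho(t)e_S=e_S\rho(t)$ gives $T^jv=I^{j/2}e_S\rho(t^j)v$, and the stated formula
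follows. Next,
\[
\|Tv\|^2=I\,\|e_{S'}v\|^2=I\,(e_{S'}v,v)=\sum_{x\in S'/S}(\rho(x)v,v).
\]
Let $x=e^Y\in S'\setminus S$. Since $Y\notin\fs$, there is $Y'\in\pp^b\Lat_-$ with
$\psi(\varpi^{-n}\Bf(Y,Y'))\ne1$. Put $y=e^{Y'}$. Then $xyx^{-1}\in J_0$, and
$\chi(xyx^{-1})\ne\chi(y)$ by \eqref{eq:commutator}. These two numbers are the
eigenvalues of $\rho(xyx^{-1})$ on $v$ and on $\rho(x)v$. Hence $(\rho(x)v,v)=0$,
and the sum reduces to $\|v\|^2$.
\end{proof}

\subsection{Escape to infinity}

\begin{proof}[Proof of Proposition~\ref{prop:nonelliptic}]
Fix a compact open subgroup $R_0$ of $P^-$, independent of $n$, with
$t^{-1}R_0t\subset R_0$. For $Y\in\uu$ we have $Y+\theta Y\in\h$ and
$\theta Y\in\uu^-$, so $\g=\h+\Lie P^-$. Hence $x_0R_0$ is open in $X$, and it
contains $x_0K_{r-C}$ for large $n$.

Let $v\in\mathcal W$ be supported in $x_0R_0$. If $j\ge0$ and $(\rho(t^j)v,v)\ne0$,
then $x_0R_0t^j$ meets $x_0R_0$. Since $R_0t^j\subset t^jR_0$, this implies
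$t^j\in ZHR_0$. Therefore
\[
t^{2j}=\theta(t^j)^{-1}t^j\in Z\,\theta(R_0)R_0.
\]
The set on the right is compact, so $j$ is bounded. By Lemma~\ref{lem:isometry},
there is $j_0\ge1$ such that the vectors $T^{ij_0}v$, $i\ge0$, are pairwise
orthogonal and of equal norm.

Let $w\in\mathcal W$ be an eigenvector of $T$. Its eigenvalue has absolute value
one, so
\[
|(T^{ij_0}v,w)|=|(T^{ij_0}v,T^{ij_0}w)|=|(v,w)|\qquad(i\ge0).
\]
Bessel's inequality forces $(v,w)=0$. Now let $\pi\subset L^2(X)$ be a discrete
series. Irreducible unitary representations of $G$ are admissible, so
$\pi\cap\mathcal W$ is finite-dimensional. It is stable under the isometry $T$,
hence spanned by eigenvectors of $T$. Thus $v$ is orthogonal to
$\pi\cap\mathcal W$, and so to $\pi$. By Lemma~\ref{lem:extension}, so is
$f_{n,\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Pi$ be $\Pi_{\mathrm{cusp}}$ or $\Pi_{\mathrm{disc}}$, and let
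$\lambda\in\Lambda_\q$ be generic. By Propositions~\ref{prop:elliptic}
and~\ref{prop:nonelliptic}, the number $\|\Pi f_{n,\lambda}\|^2\in[0,1]$ is eventually
$1$ if $\lambda$ is elliptic and eventually $0$ otherwise. Apply dominated
convergence in Lemma~\ref{lem:fourier}.
\end{proof}

\section{The elliptic density}\label{sec:density}

We now prove Theorem~\ref{thm:C}. Its first two conditions are equivalent by
\S\ref{sec:cartan}. The Cartan tori of the adjoint group are the products
$\prod\Res_{F_i/F}\bA_i$ of Cartan tori of the factors. So it suffices to show
that a factor has an anisotropic Cartan torus if and only if it is not
exceptional.

\subsection{Trace forms}

\begin{lemma}[Non-squares with given norm]\label{lem:norm}
Let $k\ge1$ and $\delta\in F^\times$. Suppose that $\delta$ is not a square, or that
$k$ is even, or that $p=2$ and $k>1$. Then there are a field extension $K/F$ of
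degree $k$ and a non-square $\delta'\in K^\times$ with
$N_{K/F}\delta'\in\delta F^{\times2}$.
\end{lemma}

\begin{proof}
First let $\delta$ be a non-square. Then any $\delta'$ with the required norm is a
non-square, so by forming a tower we may assume that $k$ is odd or $k=2$. For odd
$k$ take any $K$ and $\delta'=\delta$. For $k=2$ take $K=F(\sqrt a)$, where $a$ is a
non-square with Hilbert symbol $(\delta,a)=1$.

Now let $\delta$ be a square. By the first case, it is enough to find $K_1/F$ of
degree dividing $k$ and a non-square of $K_1$ with square norm. If $k$ is even,
take $K_1$ quadratic and an element of $F^\times\setminus K_1^{\times2}$. If $p=2$ and
$k>1$, any $K_1$ of degree $k$ will do, as it has more square classes than $F$.
\end{proof}

In a quaternion algebra with an orthogonal involution, split or not, the
self-adjoint elements of trace zero form a plane on which $x\mapsto x^2$ is a
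non-degenerate quadratic form. By (F1),
\begin{equation}\label{eq:plane}
\text{there is such an $x$ with $x^2\ne0$ outside any one given square class.}
\end{equation}

\begin{proposition}[Self-adjoint fields]\label{prop:fields}
Let $V$ be a quadratic space over $F$ or a skew-hermitian space over the
quaternion division algebra $D$, and suppose that $\End(V)$ has degree $d\ge3$.
Then $\End(V)$ contains a field of degree $d$ over $F$ consisting of self-adjoint
elements if and only if $V$ is not exceptional.
\end{proposition}

\begin{proof}
\emph{Odd degree.} Here $V$ is quadratic. Let $E=F(y)$ be a field of degree $d$ and
let $g$ be the minimal polynomial of $y$. The forms on $E$ for which $E$ acts by
self-adjoint operators are
\[
Q_a(x)=\Tr_{E/F}\bigl(ax^2/g'(y)\bigr),\qquad a\in E^\times.
\]
By Euler's formula the elements $1,y,\dots,y^{(d-3)/2}$ span a totally isotropic
subspace for $Q_1$, so $Q_1$ is split. Since $d$ is odd, $F^\times/F^{\times2}$ injects
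into $E^\times/E^{\times2}$, and the Hilbert symbol of $E$ is non-degenerate on the
image. If $p$ is odd, the two groups are equal, and every $Q_a$ is similar to $Q_1$.
So exactly the split spaces occur.

Let $p=2$. The orthogonal complement of $F^\times/F^{\times2}$ is the kernel of the
norm $E^\times/E^{\times2}\to F^\times/F^{\times2}$. It is nontrivial and
non-degenerate, so it contains $a,a'$ with $(a,a')=-1$. The form
$\langle1,-a,-a',aa'\rangle$ over $E$ is anisotropic. By (F2), the class
$Q_1-Q_a-Q_{a'}+Q_{aa'}$ in the Witt group of $F$ is nonzero. These four forms have
the same determinant, so they would be isometric if they were all split. Hence
both similarity classes occur.

\smallskip\noindent\emph{Even degree: existence.} Let $d=2k$, let $\delta$ be the
discriminant of $V$, and suppose that $V$ is not exceptional. We claim that $V$ is
the transfer, from some field $K$ of degree $k$, of a binary quadratic space or of a
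skew-hermitian space of rank one over $D_K$. Then \eqref{eq:plane}, applied over $K$,
gives a self-adjoint field $K(x)$ of degree $d$.

Suppose that Lemma~\ref{lem:norm} applies, and let $K$ and $\delta'$ be as there. For
the spaces in question, the transfer of a space of discriminant $\delta'$ has
discriminant $N_{K/F}\delta'$. If $V$ is quadratic, the two binary spaces over $K$ of
discriminant $\delta'$ have non-isometric transfers by (F2). One of these is $V$, by
(F1). If $V$ is skew-hermitian, choose a pure quaternion $u\in D_K$ with
$u^2=\delta'$. The transfer of $\langle u\rangle$ is $V$ by (F3). If
Lemma~\ref{lem:norm} does not apply, then $\delta$ is a square and $k$ and $p$ are odd.
Since $V$ is not exceptional, it is a hyperbolic quadratic space, and it is the
transfer of a hyperbolic plane.

\smallskip\noindent\emph{Even degree: nonexistence.} Let $V$ be exceptional, so that
$p$ and $k=d/2$ are odd. Suppose that $E$ is a self-adjoint field of degree $d$. Let
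$\varepsilon$ be a non-square unit of $F$. If the residue degree of $E/F$ is even,
then $\varepsilon$ is a square in $E$. Otherwise the ramification index is even, and
$\varpi$ or $\varepsilon\varpi$ is a square in $E$. So $E$ contains a quadratic
extension $K$ of $F$.

The centralizer of $K$ in $\End(V)$ is a central simple $K$-algebra of odd degree
$k$, on which the adjoint is an involution of the first kind. It is therefore
$\End(V')$ for a quadratic space $V'$ over $K$. It contains $E$, so $V'$ is split by
the case of odd degree. Hence it contains an idempotent $e$ of rank $(k-1)/2$ with
$e^*e=0$. In $\End(V)$ the element $e$ has reduced rank $k-1$, and $eV$ is totally
isotropic. Thus the endomorphism algebra of the anisotropic kernel of $V$ has degree
at most $2$. But this degree is $4$ in case (E1) and $6$ in case (E2).
\end{proof}

\subsection{Restricted root systems of type \texorpdfstring{$\mathrm A$}{A}}

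We use the table of restricted root systems and their multiplicities in
\cite[Chapter~X]{Hel78}.

\begin{proposition}[Type $\mathrm A$]\label{prop:typeA}
A factor with restricted root system $\mathrm A_{d-1}$ has an anisotropic Cartan
torus if and only if it is not exceptional.
\end{proposition}

\begin{proof}
We write $F$ for the field of definition of the factor. Let $d=2$, so that
$\Sigma=\{\pm\alpha\}$, and let $m$ be the multiplicity of $\alpha$. An element
$\lambda\in\q$ with $\langle\lambda,\lambda\rangle\ne0$ is regular, and
$\langle\lambda,\lambda\rangle=2m\,\alpha(\lambda)^2$. The torus $\bA_\lambda$ is split
if and only if $\alpha(\lambda)\in F$. Since $\dim\q=m+1\ge2$, by (F1) we can make
$\langle\lambda,\lambda\rangle/2m$ a non-square.

Let $d\ge3$. Over $\bar F$ the pair $(\g,\h)$ is one of
\[
(\mathfrak{sl}_d,\mathfrak{so}_d),\quad
(\mathfrak{sl}_d\oplus\mathfrak{sl}_d,\mathfrak{sl}_d),\quad
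(\mathfrak{sl}_{2d},\mathfrak{sp}_{2d}),\quad(\mathfrak e_6,\mathfrak f_4).
\]
In each case $\h=\Der\mathcal J$ for a simple Jordan algebra $\mathcal J$ of degree $d$,
and $\q$ is the space $\mathcal J_0$ of elements of trace zero, acting on $\mathcal J$ by
multiplication. The centralizer of $\theta$ in $\Aut\g$ is
$\Aut\mathcal J\times\langle\theta\rangle$; the groups $\Aut\mathcal J$ are
$\mathrm{PGO}_d$, $\PGL_d\rtimes\Z/2$, $\mathrm{PGSp}_{2d}$ and $\mathrm F_4$. By Galois
descent,
\[
\h=\Der\mathcal J,\qquad\q=\sqrt c\,\mathcal J_0
\]
for an $F$-form $\mathcal J$ and some $c\in F^\times$. The Lie algebras of the Cartan
tori are the spaces $\sqrt c\,(E\cap\mathcal J_0)$, where $E\subset\mathcal J$ is an
\'etale subalgebra of dimension $d$. The roots are proportional to the differences of
the elements of $\Hom(E,\bar F)$. So the rational character group of the torus is the
permutation module on $\Hom(E,\bar F)$ with one trivial summand removed, twisted by
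the character of $F(\sqrt c)/F$. The torus is therefore anisotropic exactly when
\begin{itemize}
\item $c$ is a square and $E$ is a field, or
\item $c$ is not a square and no field factor of $E$ contains $\sqrt c$.
\end{itemize}
We go through the forms $\mathcal J$, which are listed in \cite[\S37]{KMRT98}. Note that
for a given quadratic extension there is a field of degree $d$ not containing it:
take an unramified or a totally ramified one.

\smallskip\noindent\emph{A central simple algebra.} Every field of degree $d$ embeds in
it, so we can choose a suitable field $E$.

\smallskip\noindent\emph{Self-adjoint operators on a hermitian space over a quadratic
field $K$.} These are all the forms coming from unitary involutions, as $F$ is
$p$-adic. If $c$ is not a square, an orthogonal basis gives $E=F^d$. Otherwise choose
a field $E\not\supset K$ of degree $d$. For $a\in E^\times$, the hermitian form
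$\Tr_{EK/K}(ax\bar y)$ on $EK$ has determinant $N_{E/F}(a)\disc(E/F)$. By local class
field theory $N_{E/F}E^\times\not\subset N_{K/F}K^\times$, so both hermitian spaces of
dimension $d$ arise. On each of them $E$ acts by self-adjoint operators.

\smallskip\noindent\emph{Symplectic involutions and Albert algebras.} Over $F$ these
give the hermitian $d\times d$ matrices over a quaternion algebra or over the split
octonions. They contain the hermitian matrices over a quadratic field, so the
preceding case applies.

\smallskip\noindent\emph{Orthogonal involutions.} Here $\mathcal J$ consists of the
self-adjoint operators on a space $V$ as in Proposition~\ref{prop:fields}. If $c$ is a
square, then the factor is $\PGL(V)$ with $\theta(g)=(g^*)^{-1}$, and that proposition
gives the result. If $c$ is not a square, choose an orthogonal basis. For quadratic
$V$ take $E=F^d$. For skew-hermitian $V$, apply \eqref{eq:plane} on each line to get
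$E=\prod F(x_i)$ with $x_i^2\notin cF^{\times2}$.
\end{proof}

\subsection{Descent}

Let $\bA$ be a Cartan torus with restricted root system $\Sigma$. We call a subset
$\Sigma'\subsetneq\Sigma$ \emph{elliptic} if it is Galois-stable,
$\Sigma'=\Sigma\cap\Z\Sigma'$, and no nontrivial $F$-cocharacter of $\bA$ is orthogonal
to $\Sigma'$. Let $\bG'$ be the identity component of the centralizer of
$\bigcap_{\alpha\in\Sigma'}\ker\alpha$. It is a proper $\theta$-stable reductive
$F$-subgroup. Its restricted root system is $\Sigma'$, with the same multiplicities as
in $\bG$.

\begin{lemma}[Descent]\label{lem:descent}
Let $\Sigma'$ be elliptic. If $\bG'_{\mathrm{der}}$ has an anisotropic Cartan torus,
then so does $\bG$.
\end{lemma}

\begin{proof}
The torus $\bA_1=(\bigcap_{\alpha\in\Sigma'}\ker\alpha)^\circ$ is anisotropic,
$\theta$-split and central in $\bG'$. Its product with an anisotropic Cartan torus of
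$\bG'_{\mathrm{der}}$ is an anisotropic $\theta$-split torus of dimension $\dim\bA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We argue by induction on $\dim\bG$, with $F$ varying. We may assume that $\bG$ is a
single factor over $F$ and that $\theta\ne1$. By Proposition~\ref{prop:typeA} we may
also assume that $\Sigma$ is not of type $\mathrm A$. By Lemma~\ref{lem:descent} it
suffices to find an elliptic $\Sigma'$ such that $\bG'_{\mathrm{der}}$ has no
exceptional factor. An exceptional factor is an inner form, and its restricted root
system is
\begin{equation}\label{eq:bad}
\mathrm A_{d-1}\text{ with }d\ge3,\ 4\nmid d,\text{ and multiplicity one.}
\end{equation}

\smallskip\noindent\emph{Types $\mathrm B_l$, $\mathrm C_l$, $\mathrm{BC}_l$ and
$\mathrm F_4$.} Take any $\bA$, and let $\Sigma'$ consist of the longest roots. It has
full rank and is elliptic. Its components are of type $\mathrm A_1$, $\mathrm A_3$ or
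$\mathrm D_l$ with $l\ge4$, so none is as in \eqref{eq:bad}.

\smallskip\noindent\emph{Types $\mathrm D_l$ $(l\ge4)$, $\mathrm E_l$ and $\mathrm G_2$:
the subsystem.} By the table, either $\bG$ is absolutely simple and the Cartan tori are
maximal tori, or $\bG_{\bar F}$ is a product of two simple groups and all
multiplicities are $2$. In both cases the centralizer of a Cartan torus is a torus. So
there is a Borel subgroup $\bB$ over $\bar F$ opposite to $\theta\bB$.

Let $\mathcal P$ be the variety of geometric conjugates of a minimal parabolic
$F$-subgroup. It is stable under $\theta$ and under passage to opposites. If
$\bP\in\mathcal P$ contains $\bB$, then $\theta\bP$ is the unique member of $\mathcal P$
containing $\theta\bB$, so it is opposite to $\bP$. This is an open condition on $\bP$,
and $\mathcal P(F)$ is Zariski dense. Hence there is a minimal parabolic $F$-subgroup
$\bP_0$ opposite to $\theta\bP_0$.

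Let $\bS_0$ be the maximal split torus of $\bM_0=\bP_0\cap\theta\bP_0$ and let $\Delta$
be the set of simple relative roots for $\bP_0$. Then $-\theta$ permutes $\Delta$. The
maximal $\theta$-split subtorus $\bS$ of $\bS_0$ has a strictly dominant cocharacter, so
its centralizer is $\bM_0$. Choose a Cartan torus $\bA\supset\bS$. It lies in $\bM_0$, so
its maximal split subtorus is $\bS$.

By the classification over $p$-adic fields \cite{Tit66}, a simple group of one of the
present types is isotropic, and its relative root system is not of type $\mathrm A$.
So some $a\in\Delta$ has coefficient $2$ in the highest root $\tilde a$ of its component.
Put $O=\{a,-\theta a\}$. Let $\eta$ be the cocharacter of $\bS_0$ with value $1$ on $O$ and
$0$ on $\Delta\setminus O$; it exists as $\bG$ is adjoint, and it takes values in $\bS$.
Put $k=\langle\tilde a,\eta\rangle\ge2$ and
\[
\Sigma'=\{\alpha\in\Sigma:k\text{ divides }\langle\alpha,\eta\rangle\}.
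\]
The elements of $\Sigma$ and the relative roots have the same nonzero restrictions to
$\bS$. Thus $\Sigma'\ne\Sigma$, since $\langle a,\eta\rangle=1$. A cocharacter of $\bS$
orthogonal to $\Sigma'$ vanishes on $\Delta\setminus O$, so it is a multiple of $\eta$. It
also vanishes on $\tilde a$, so it is trivial. Hence $\Sigma'$ is elliptic.

If the multiplicities are $2$, we are done by \eqref{eq:bad}. Otherwise $\bA$ is a maximal
torus of $\bM_0$, so $\bS=\bS_0$ and $k=2$. Then $\Sigma'$ is the root system of the
centralizer of the involution $\eta(-1)$. The possibilities are as follows.
\[
\begin{array}{c|ccccc}
\Sigma&\mathrm D_l&\mathrm E_6&\mathrm E_7&\mathrm E_8&\mathrm G_2\\\hline
\Sigma'&\mathrm D_j\mathrm D_{l-j},\ \mathrm A_{l-1}&\mathrm A_1\mathrm A_5,\ \mathrm D_5&
\mathrm A_7,\ \mathrm A_1\mathrm D_6,\ \mathrm E_6&\mathrm D_8,\ \mathrm A_1\mathrm E_7&
\mathrm A_1\mathrm A_1
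\end{array}
\]
A component as in \eqref{eq:bad} can occur only for $\mathrm A_{l-1}\subset\mathrm D_l$ with
$l\ge5$, and for $\mathrm A_1\mathrm A_5\subset\mathrm E_6$. In both cases the stabilizer of
$\Sigma'$ in $\Aut\Sigma$ is $W(\Sigma')\times\{\pm1\}$, and $-1$ is an outer automorphism of
the component in question.

\smallskip\noindent\emph{The case $\mathrm A_{l-1}\subset\mathrm D_l$.} Since $\Sigma'$ is
elliptic, the Galois group acts nontrivially on the line orthogonal to it. So it does not
act through $W(\Sigma')$. Thus $\bG'_{\mathrm{der}}$ is an outer form and is not
exceptional.

\smallskip\noindent\emph{The case $\mathrm A_1\mathrm A_5\subset\mathrm E_6$.} Suppose that
the factor of type $\mathrm A_5$ is exceptional. Then the Galois group acts through
$W(\Sigma')$, and $\bG$ is an inner form. As $\bG'\supset\bM_0$, the groups $\bG$ and $\bG'$
have the same anisotropic kernel. All its components are therefore of type
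$\mathrm A_1$. The nonsplit inner form of $\mathrm E_6$ has anisotropic kernel
$\mathrm A_2\mathrm A_2$ \cite{Tit66}. Hence $\bG$ and $\bA$ are split, and for \emph{every}
root $\alpha$ the subsystem $\{\pm\alpha\}\cup\alpha^\perp$, of type
$\mathrm A_1\mathrm A_5$, is elliptic. We show that one of them gives no exceptional factor.

The involution $\theta$ differs from a Chevalley involution by an element of $A$. In a
Chevalley basis we thus have $\theta e_\beta=-\gamma(\beta)e_{-\beta}$, where
$\gamma:\Z\Sigma\to F^\times$ is a homomorphism. Let $\beta_1,\dots,\beta_5$ be simple roots
of $\alpha^\perp$, in their natural order. On the corresponding $\mathfrak{sl}_6$, the
involution comes from a quadratic form $\langle a_1,\dots,a_6\rangle$ with
$a_i/a_{i+1}=\gamma(\beta_i)$. Taking for $\alpha$ the highest root, one sees that
$\alpha\equiv\beta_1+\beta_3+\beta_5$ modulo $2\Z\Sigma$. So this form has discriminant
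$-\gamma(\alpha)$. If some $-\gamma(\alpha)$ is not a square, the form for that $\alpha$ is not
exceptional, by (F1) and (F2). Otherwise, considering three roots $\alpha$, $\beta$ and
$\alpha+\beta$, we see that $-1$ and all the $\gamma(\beta)$ are squares. Then all the forms
are hyperbolic, and again they are not exceptional.
\end{proof}

\section{The Steinberg representation and existence of discrete series}\label{sec:steinberg}

\begin{proposition}[Exceptional factors]\label{prop:steinberg}
Let $V$ be exceptional, $\bG=\PGL(V)$, $\theta(g)=(g^*)^{-1}$ and $\bH=\bG^\theta$. Then a
twist of the Steinberg representation of $G$ by a character of order at most two is a
discrete series of $X$.
\end{proposition}

We use the following theorem of Kato and Takano \cite[Proposition~4.10]{KT10}. Let $p$ be
odd, let $\pi$ be an irreducible smooth square-integrable representation of $G$, and let
$\ell$ be a $G^\theta$-invariant linear form on $\pi$. Then the functions
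$g\mapsto\ell(\pi(g)v)$ are square-integrable on $ZG^\theta\backslash G$. So we only have
to construct a nonzero invariant form. Here $H$ is the group of similitudes of $V$ modulo
$F^\times$. We write $\mu(g)$ for the multiplier of a similitude $g$.

\subsection{Flags and words}

Let $p$ be odd and put $\mathcal S=F^\times/F^{\times2}$. Let $(V,h)$ be any quadratic or
skew-hermitian space, of rank $k$. The \emph{letter} of an anisotropic line spanned by
$v$ is the class in $\mathcal S$ of $h(v,v)$ in the quadratic case, and of $h(v,v)^2$ in the
skew-hermitian case. Let $x=(V_i)_{0\le i\le k}$ be a complete flag of non-degenerate
subspaces. Its \emph{word} $\word(x)\in\mathcal S^k$ is the sequence of the letters of the
lines $V_i\cap V_{i-1}^\perp$. These flags form an open subset of full measure in the flag
manifold, on which $\word$ is locally constant. A similitude $g$ multiplies all letters by
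$\mu(g)$ in the quadratic case, and preserves them in the skew-hermitian case.

A \emph{frame} is an ordered decomposition $V=L_1\oplus\dots\oplus L_k$ into lines such that
the sum of any subset of the lines is non-degenerate. Its \emph{apartment class} is the
formal sum of flags
\[
[L_1,\dots,L_k]=\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\,
\bigl(L_{\sigma(1)}\subset L_{\sigma(1)}\oplus L_{\sigma(2)}\subset\cdots\bigr).
\]
Extend $\word$ linearly, and let $\mathcal Z(V)\subset\C[\mathcal S^k]$ be the span of the
elements $\word[L_1,\dots,L_k]$.

Give $\mathcal R=\bigoplus_{k\ge0}\C[\mathcal S^k]$ the signed shuffle product $*$: the product
of two words is the sum of their shuffles, each taken with the sign of the shuffle
permutation. Frames of $V$ and $V'$ together form a frame of the orthogonal sum
$V\perp V'$. An ordering of its lines is a shuffle of orderings of the two frames, and the
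words are shuffled accordingly. Hence
\begin{equation}\label{eq:shuffle}
\mathcal Z(V)*\mathcal Z(V')\subset\mathcal Z(V\perp V').
\end{equation}
With the coproduct given by deconcatenation, $\mathcal R$ is a connected graded-commutative
Hopf algebra over $\C$. By Leray's theorem \cite[Theorem~7.5]{MM65}, it is the free
graded-commutative algebra on any graded complement of the decomposable elements in
positive degrees. In degree two the decomposable elements are the alternating tensors.
We conclude that
\begin{equation}\label{eq:nzd}
\text{a nonzero symmetric tensor in $\C[\mathcal S^2]$ is not a zero divisor in $\mathcal R$.}
\end{equation}

\begin{lemma}[Nonvanishing]\label{lem:words}
If $V$ is exceptional, then $\mathcal Z(V)\ne0$. If moreover $V$ is quadratic of even
dimension, then $\mathcal Z(V)$ has a nonzero element which is unchanged when all letters are
multiplied by $-1$.
\end{lemma}

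\begin{proof}
In a plane, any two distinct anisotropic lines form a frame. So for a plane, $\mathcal Z$
contains the difference of the words of any two non-degenerate flags. For a hyperbolic
plane it therefore contains
\[
z=(1,-1)+(-1,1)-(\varpi,-\varpi)-(-\varpi,\varpi)
\qquad\text{or}\qquad z=(\varepsilon,\varepsilon)-(\varpi,\varpi),
\]
in the quadratic and skew-hermitian cases respectively. Here $\varepsilon$ is a non-square
unit. In both cases $z$ is a nonzero symmetric tensor, and in the first it is invariant
under $-1$. By \eqref{eq:shuffle} and \eqref{eq:nzd}, it suffices to prove the assertions
for the anisotropic kernel $V_0$ of $V$.

Suppose that $V$ is skew-hermitian or that $-1$ is a square. Then two orthogonal lines with
the same letter span a hyperbolic plane. So the lines of an orthogonal basis of $V_0$ have
distinct letters, and their product in $\mathcal R$ is nonzero. The invariance under $-1$ is
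automatic when $-1$ is a square.

Suppose that $V$ is quadratic and $-1$ is not a square. Scaling the form only permutes the
letters, so we may assume that $V_0$ is $\langle1,1\rangle\perp\langle\varpi\rangle$ or
$\langle1,1\rangle\perp\langle\varpi,\varpi\rangle$. As $-1$ is a sum of two squares, we have
$\langle a,a\rangle\simeq\langle-a,-a\rangle$. Thus
$y_a=(a,a)-(-a,-a)$ lies in $\mathcal Z(\langle a,a\rangle)$. By \eqref{eq:nzd}, the products
$y_1*(\varpi)$ and $y_1*y_\varpi$ are nonzero. The second is invariant under $-1$, since both
of its factors change sign.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steinberg}]
The Steinberg representation $\St$ is the quotient of the space of locally constant
functions on the manifold of complete flags by the span of the functions pulled back from
the partial flag manifolds. It is isomorphic to its contragredient. We may therefore
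realize it as the space of smooth complex measures on the manifold of complete flags whose
images on all the partial flag manifolds vanish. Define
\[
\Phi:\St\longrightarrow\C[\mathcal S^k],\qquad\Phi(m)=\int\word(x)\,dm(x).
\]
The integrand is bounded and defined almost everywhere. An apartment class, viewed as a
combination of point masses, has image zero on every partial flag manifold. Its average
over a compact open subgroup therefore lies in $\St$. If the subgroup is small enough,
$\Phi$ sends this average to $\word[L_1,\dots,L_k]$. So the image of $\Phi$ contains
$\mathcal Z(V)$.

If $V$ is skew-hermitian, then $\Phi$ is $H$-invariant. The same holds if $V$ is quadratic of
odd dimension, since then all multipliers are squares. In these cases
Lemma~\ref{lem:words} gives a nonzero invariant form on $\St$.

Let $V$ be quadratic of dimension $k\equiv2\pmod4$. Decompose $\C[\mathcal S^k]$ under the
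action of $\mathcal S$ which multiplies all the letters. By Lemma~\ref{lem:words}, $\Phi$ has
a nonzero component for a character $\xi$ of $\mathcal S$ with $\xi(-1)=1$. So $\St$ has a
nonzero linear form which transforms under $H$ by $\xi\circ\mu$. For a similitude $g$ we
have $\det g=\pm\mu(g)^{k/2}$ with $k/2$ odd, whence $\xi(\mu(g))=\xi(\det g)$. Since $k$ is
even, $\xi\circ\det$ is a character of $G$, and the form is invariant on
$\St\otimes(\xi\circ\det)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

Let $\bG$ be reductive, with adjoint group $\bG_{\ad}$. Put
\[
X_{\ad}=G_{\ad}^\theta\backslash G_{\ad}=\prod_iX_i,\qquad X_i=G_i^{\theta_i}\backslash G_i.
\]
If $X_i$ is not exceptional, then it has a generic elliptic element by
Theorem~\ref{thm:C}. By Proposition~\ref{prop:elliptic} it has a relatively cuspidal
representation, and infinitely many if $\theta_i\ne1$. If $X_i$ is exceptional, it has a
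discrete series by Proposition~\ref{prop:steinberg}. Taking tensor products proves the
theorem for $X_{\ad}$.

The group $G/Z$ is open and of finite index in $G_{\ad}$, and the image of $H$ is open and
of finite index in $G_{\ad}^\theta$. So $X\to X_{\ad}$ is a finite covering of an open and
closed subset containing the base point. Pullback along this map is $G$-equivariant, and it
preserves square-integrability and compactness of support.

Let $\pi$ be the space of smooth vectors of one of the representations just constructed. As
$\pi$ is stable under $G_{\ad}$, it contains a function which is nonzero at the base point.
Its pullback to $X$ is thus a nonzero admissible representation of $G$ with an invariant
inner product. It contains an irreducible subrepresentation. This gives a discrete series
of $X$, which is relatively cuspidal if $\pi$ is. Finally, an irreducible representation of
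$G/Z$ occurs in only finitely many irreducible representations of $G_{\ad}$. So infinitely
many inequivalent $\pi$ give infinitely many inequivalent representations of $G$. \qed

\appendix

\section{An example}

\begin{example}[A space with exactly one discrete series]\label{ex:sl3}
Let $p>3$, let $V$ be an anisotropic quadratic space of dimension $3$, and take
$\bG=\SL(V)$ and $\bH=\SO(V)$. This pair is exceptional. As $ZH$ is compact, the discrete
series of $X$ are the square-integrable representations of $G$ with a $ZH$-fixed vector. The
square-integrable representations of $\SL_3(F)$ are $\St$ and the supercuspidal ones.

A supercuspidal representation with an $H$-fixed vector lies in a supercuspidal
representation of $\GL_3(F)$, which is tame since $p>3$. After a twist, the latter has a
vector fixed by $\mathrm O(V)=H\times\{\pm1\}$. Hakim and Lansky \cite{HL12} prove that in odd
dimension a tame supercuspidal representation can be distinguished by an orthogonal group
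only if that group is quasi-split. So no supercuspidal representation occurs, and $X$ has no
relatively cuspidal representation.

The space $V$ represents three square classes, and each plane in $V$ represents two. By
Witt's theorem, $H$ has three orbits on lines, three on planes and six on complete flags.
The standard resolution of the Steinberg representation gives
\[
\dim\St^H=6-3-3+1=1.
\]
The discrete spectrum of $X$ is therefore a single copy of $\St$, although $X$ has no
anisotropic Cartan torus.
\end{example}

\end{document}
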